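\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\PCSP}{\operatorname{PCSP}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\alt}{\operatorname{alt}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}

\title{Promise Constraint Satisfaction:\\ Bounded Alternation and a Dichotomy Beyond Symmetry}
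\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Schaefer's theorem, every Boolean constraint satisfaction problem (CSP) is in $\mathsf P$ or is $\NP$-hard. In a promise CSP (PCSP) each constraint has a strong form and a weak form. Brakensiek and Guruswami proved a dichotomy for Boolean PCSPs whose relations are symmetric and which allow negations, and Ficak, Kozik, Ol\v{s}\'ak and Stankiewicz removed the negations. For Boolean PCSPs containing the simplest asymmetric constraint, $x\le y$, a dichotomy has been known only under the Rich $2$-to-$1$ Conjecture.

\smallskip
We prove unconditionally that, over any finite domains, a PCSP whose polymorphisms have \emph{bounded alternation} is either solved by linear programming or $\NP$-hard. This covers every PCSP containing a linear order, whatever its other relations are, and in particular it settles the ordered Boolean case. We deduce that the symmetric Boolean dichotomy survives the addition of arbitrary non-promise relations, which gives one statement containing both it and Schaefer's dichotomy. The hardness proof adapts a method introduced by OpenAI for graph coloring, and combines it with a new sharp threshold theorem for minors obtained by cutting a circle at random.
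\end{abstract}

\tableofcontents

\section{Introduction}

A constraint satisfaction problem (CSP) asks whether variables can be given values from a finite domain so that prescribed tuples of them lie in prescribed relations. When the relations come from a fixed finite list, the problem is in $\mathsf P$ or is $\NP$-hard. Schaefer~\cite{Sch} proved this for the Boolean domain, and Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk} proved it for all finite domains.

A \emph{promise} CSP is given by a finite family $\Gamma$ of pairs $(P,Q)$, where the relation $Q$ relaxes the relation $P$~\cite{AGH,BG}. The problem $\PCSP(\Gamma)$ is to tell instances that are satisfiable using the relations $P$ from instances that are unsatisfiable even using the relations $Q$. The following question of Brakensiek and Guruswami~\cite{BG} is open even on the Boolean domain.

\begin{ques}\label{q:main}
Is every $\PCSP(\Gamma)$ either in $\mathsf P$ or $\NP$-hard, and which property of $\Gamma$ decides between the two?
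\end{ques}

Four classes of Boolean examples show where the known answers stop.

\smallskip\noindent\textbf{\emph{Symmetric PCSPs.}}
A relation is symmetric if it is invariant under permuting its coordinates. The main theorem of~\cite{BG} is a dichotomy for symmetric $\Gamma$ that \emph{allow negations}, that is, contain the pair $(\neq,\neq)$. Ficak, Kozik, Ol\v{s}\'ak and Stankiewicz~\cite{FKOS} extended it to all symmetric $\Gamma$.

\smallskip\noindent\textbf{\emph{Symmetric promises with ordinary side constraints.}}
These theorems do not contain Schaefer's, since Horn clauses, for instance, are not symmetric. They do not apply to an instance that mixes symmetric promise constraints with such clauses.

\smallskip\noindent\textbf{\emph{Ordered PCSPs.}}
Here $\Gamma$ contains $(\le,\le)$ and is otherwise arbitrary. Brakensiek, Guruswami and Sandeep~\cite{BGS} proved a dichotomy for this class assuming the Rich $2$-to-$1$ Conjecture of Braverman, Khot and Minzer~\cite{BKM}.

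\smallskip\noindent\textbf{\emph{Discrepancy with arbitrary side constraints.}}
Let $\Gamma$ allow negations and contain the pair in which $P\subseteq\{0,1\}^{2m}$ consists of the strings with $m-1$ or $m$ ones, and $Q$ forbids only $1^{2m}$. The theorem of~\cite{BG} applies only if all other pairs in $\Gamma$ are symmetric too.

\medskip
We answer Question~\ref{q:main} for all four classes. A \emph{geodesic} is a sequence of $k+1$ points of $\{0,1\}^k$ that leads from a point to its complement, flipping one bit at each step. For example, $00,01,11$ is a geodesic in the relation $\le$. The last relation $P$ above also contains one: start with $m$ ones, and alternately switch a one off and a zero on.

\begin{thm}[Main]\label{thm:boolean}
Let $\Gamma$ be a finite family of Boolean promise relations which satisfies at least one of the following conditions.
\begin{enumerate}
\item[(a)] For every $(P,Q)\in\Gamma$, either $P=Q$ or both $P$ and $Q$ are symmetric.
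\item[(b)] For some $(P,Q)\in\Gamma$, of arity $k$, we have $Q\ne\{0,1\}^k$ and $P$ contains a geodesic from $0^k$ to $1^k$.
\item[(c)] $\Gamma$ allows negations, and for some $(P,Q)\in\Gamma$, of arity $k$, we have $Q\neq\{0,1\}^k$ and $P$ contains a geodesic.
\end{enumerate}
If $\Gamma$ has block-symmetric polymorphisms with arbitrarily large blocks, then $\PCSP(\Gamma)$ is in $\mathsf P$. Otherwise it is $\NP$-hard.
\end{thm}

Case (a) contains the dichotomies of~\cite{Sch},~\cite{BG} and~\cite{FKOS}. Case (b) contains the dichotomy of~\cite{BGS}, with the conjecture removed. In cases (b) and (c), nothing is assumed about the remaining members of $\Gamma$.

The new cases all come from one theorem about \emph{polymorphisms}, the functions that combine solutions of the strong constraints into a solution of the weak ones. This theorem is not restricted to the Boolean domain. The \emph{alternation} of a function is the largest number of times its value can change while some of its inputs are switched, in stages, from one fixed value to another. A function is \emph{nearly concentrated} if, for most distributions on the domain, it is almost constant on independent samples.

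\begin{thm}[Informal version of Theorem~\ref{thm:main}]\label{thm:informal}
Let $\Gamma$ be a template over any finite domains whose polymorphisms have bounded alternation. If $\Gamma$ has nearly concentrated polymorphisms, then linear programming solves $\PCSP(\Gamma)$. Otherwise $\PCSP(\Gamma)$ is $\NP$-hard.
\end{thm}

The hypothesis holds whenever $\Gamma$ contains a pair made of a linear order and a partial order. Ordered PCSPs therefore have a dichotomy over every finite domain.

\subsection{Proof Overview}

The proof of Theorem~\ref{thm:informal} has three parts. First, we show that nearly concentrated polymorphisms round the linear programming relaxation. We mix LP solutions at random, so that every variable receives a generic distribution.

Second, we find nearly concentrated minors of a polymorphism $f$. Place the coordinates of $f$ on a circle, cut the circle into $N$ cells at independent random points, and identify the coordinates within each cell. Bounded alternation has two consequences for this random minor. Its statistics are Lipschitz functions of the placement, in the supremum metric, and its total variation is bounded independently of $N$. Suppose that rotating the placement by $1/N$ barely changes the statistics. Then all $N$ cells are about equally influential, so none is influential, and the minor is nearly concentrated. The cuts must be random for the Lipschitz bound to hold, since $f$ could depend entirely on coordinates placed next to a fixed cut.

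Third, we reduce from ordinary Label Cover. For Lipschitz statistics on a long tower of minors, we show that either some placement is almost invariant under rotation, or two separated parts of the tower select a common label. If there are no nearly concentrated polymorphisms, the second alternative always holds, and it decodes to a good labeling.

\subsection{Is There a Full Boolean Dichotomy?}

We do not resolve Question~\ref{q:main} for all Boolean $\Gamma$. The Parity and Alternating-Threshold functions of~\cite{BG} have unbounded alternation. For this reason, case (a) of Theorem~\ref{thm:boolean} uses the theorem of~\cite{FKOS} as an ingredient, and we do not recover the dichotomy of Banakh and Kozik~\cite{BK} for templates whose polymorphisms are all linear threshold functions. Our algorithms are for the decision problem only. Within the scope of Theorem~\ref{thm:boolean}, and unless $\mathsf P=\NP$, the algorithm of~\cite{BGWZ} solves every tractable template.

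\subsection{Related Work}

The closest earlier result is that of~\cite{BGS}. Its hardness proof decodes a monotone function to its coordinates of large Shapley value, and~\cite{BGS} shows by example that this decoding fails for arbitrary $2$-to-$1$ projections. The recent perfect-completeness theorems for $4$-to-$1$ and $2$-to-$1$ games~\cite{FMW,OAI2} therefore cannot be substituted for the conjecture in that proof. Banakh and Michno~\cite{BM} extend the Shapley value approach to unate and polynomial threshold functions, still assuming the Rich $2$-to-$1$ Conjecture.

The method of Section~\ref{sec:hardness} is due to OpenAI~\cite{OAI}, who used it to prove hardness of finding large independent sets in $3$-colorable graphs. From that work we take circle-valued inputs on a layered Label Cover instance (compare~\cite{DGKR}), junta lists for small sets of layers, the alignment of these lists, and geometrically distributed coefficients. We need only one good placement, which lets us replace its distributional alignment lemma by a short Ramsey argument. We prove everything we use, so no result of~\cite{OAI} is assumed. Our main contributions are the structure theory of Section~\ref{sec:structure}, which makes this method applicable to polymorphisms, and the resulting dichotomies.

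That equal influences force a sharp threshold is an idea of Friedgut and Kalai~\cite{FK}; see Kalai and Mossel~\cite{KM} for larger alphabets. Its use for PCSPs goes back to Barto's observation on cyclic monotone polymorphisms, reported and developed in~\cite{BGS}. Our algorithm is the singleton LP test of~\cite{BG}, iterated as in~\cite{CZ}.

\subsection{Organization}

Section~\ref{sec:prelim} gives definitions and states the general result. Section~\ref{sec:alg} gives the algorithms, Section~\ref{sec:structure} studies functions of bounded alternation, and Section~\ref{sec:hardness} proves hardness. Section~\ref{sec:boolean} derives Theorem~\ref{thm:boolean}.

\section{Promise Constraint Satisfaction Problems}\label{sec:prelim}

Let $A$ and $B$ be nonempty finite sets, and write $q=|A|$ and $[n]=\{1,\dots,n\}$.

\begin{df}
A \emph{promise relation} of arity $k$ is a pair $(P,Q)$ with $P\subseteq A^k$ and $Q\subseteq B^k$. A \emph{template} $\Gamma$ is a finite family of promise relations such that a single map $A\to B$ sends each $P$ into its $Q$. It is \emph{Boolean} if $A=B=\{0,1\}$ and each $P$ is contained in its $Q$.

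An instance of $\PCSP(\Gamma)$ is a list of constraints, each applying a member $(P,Q)$ of $\Gamma$ to a tuple of variables. The answer is YES if an assignment in $A$ puts every tuple in its $P$. It is NO if no assignment in $B$ puts every tuple in its $Q$.
\end{df}

\subsection{Polymorphisms}

Let $X$ be a nonempty finite set. A function $f:A^X\to B$ is a \emph{polymorphism} of $\Gamma$ if, for every $(P,Q)\in\Gamma$ and all $y^1,\dots,y^k\in A^X$,
\[
(y^1_i,\dots,y^k_i)\in P\ \text{ for all } i\in X\quad\Longrightarrow\quad (f(y^1),\dots,f(y^k))\in Q .
\]
The set of polymorphisms is $\Pol(\Gamma)$. For $\pi:X\to X'$, the \emph{minor} $f^\pi:A^{X'}\to B$ is given by $f^\pi(y)=f(y\circ\pi)$. Minors of polymorphisms are polymorphisms. A function is \emph{block-symmetric} with respect to a partition of $X$ if permuting the coordinates inside any block leaves it unchanged. We say that $\Gamma$ has such polymorphisms \emph{with arbitrarily large blocks} if, for every $\ell$, it has one whose blocks all have size at least $\ell$.

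\subsection{Influences and Juntas}

Cubes carry the uniform measure. Let $g:[0,1]^X\to[0,1]$ be measurable. Put $\Inf_i(g)=\E|g(y)-g(y')|$, where $y'$ is obtained from a random $y$ by resampling coordinate $i$. Let $\TV_i(g)$ be the expected total variation of $g$ along the line through $y$ in direction $i$, and let $\TV(g)=\sum_i\TV_i(g)$. Then $\Inf_i(g)\le\TV_i(g)$. If $g$ is $\Lambda$-Lipschitz in the supremum metric, then $\sum_i|\partial_i g|\le\Lambda$ almost everywhere, and hence
\begin{equation}\label{eq:lip}
\sum_i\Inf_i(g)\le \TV(g)\le\Lambda .
\end{equation}
Write $\E_Jg$ for the conditional expectation of $g$ given the coordinates in $J$. The next lemma is a form of the junta theorems of Friedgut~\cite{Fri} and Austin~\cite{Aus}, and the proof is Friedgut's.

\begin{lem}\label{lem:junta}
For all $C,\eps>0$ there is $\kappa(C,\eps)\in(0,1]$ with the following property. If $\TV(g)\le C$ and $J$ contains every $i$ with $\Inf_i(g)\ge\kappa(C,\eps)$, then $\|g-\E_Jg\|_1\le\eps$.
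\end{lem}

\begin{proof}
Write each coordinate in binary, and expand $g$ in the Walsh basis, which is indexed by finite sets $S$ of digits. If $e$ is the $\ell$th digit of coordinate $i$, let $\tau_e$ flip it and put $D_eg=(g-g\circ\tau_e)/2$. A function $\psi$ on $[0,1]$ satisfies $\int_0^{1-h}|\psi(y+h)-\psi(y)|\,dy\le h\TV(\psi)$. Thus $\|D_eg\|_1\le2^{-\ell}\TV_i(g)$, and $\sum_e\|D_eg\|_1\le C$. Comparing both $g(y)$ and $g(\tau_ey)$ with $g(y')$ also gives $\|D_eg\|_1\le\Inf_i(g)$.

Since $|D_eg|\le1$, we have $\sum_S|S|\widehat g(S)^2=\sum_e\|D_eg\|_2^2\le C$. The Bonami--Beckner inequality~\cite[Chapter 9]{OD} gives
\[
\sum_{S\ni e,\ |S|\le k}\widehat g(S)^2\le3^k\|D_eg\|_{4/3}^2\le3^k\|D_eg\|_1^{3/2}.
\]
Summing over the digits of the coordinates outside $J$ yields $\|g-\E_Jg\|_2^2\le C/k+3^kC\sqrt\kappa$. Choose $k$ and then $\kappa$ so that each term is at most $\eps^2/2$.
\end{proof}

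\subsection{Alternation}

For distinct $\alpha,\beta\in A$ and $y,z\in A^X$, write $y\le_{\alpha\beta}z$ if $z$ arises from $y$ by replacing some entries $\alpha$ by $\beta$. An \emph{$\alpha\beta$-chain} is a sequence $y^0\le_{\alpha\beta}y^1\le_{\alpha\beta}\cdots\le_{\alpha\beta}y^n$. Its reverse is a $\beta\alpha$-chain. The number of \emph{changes} of $f$ along it is $|\{j:f(y^{j-1})\ne f(y^{j})\}|$.

\begin{df}
The \emph{alternation} $\alt(f)$ is the largest number of changes of $f$ along an $\alpha\beta$-chain, over all $\alpha\ne\beta$. A template has \emph{bounded alternation} if there is $K\ge1$ with $\alt(f)\le K$ for all its polymorphisms $f$.
\end{df}

\begin{prop}\label{prop:alt}
A template has bounded alternation in each of the following cases.
\begin{enumerate}
\item[(i)] It contains a pair $(\le,\preceq)$, where $\le$ is a linear order on $A$ and $\preceq$ is a partial order on $B$.
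\item[(ii)] It is Boolean and satisfies condition (b) or (c) of Theorem~\ref{thm:boolean}.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be a polymorphism. In case (i), we may assume $\alpha<\beta$ by reversing the chain. The values of $f$ along an $\alpha\beta$-chain are then nondecreasing in $\preceq$, so $\alt(f)\le|B|-1$.

Under condition (b), permute coordinates so that $P$ contains all nondecreasing $k$-tuples. Then $(f(y^1),\dots,f(y^k))\in Q$ whenever $y^1\le_{01}\dots\le_{01}y^k$. A $01$-chain with $2k-1$ changes would contain $2k$ points with alternating values. Choosing one point from each of $k$ consecutive pairs, we could spell out a tuple outside $Q$. Hence $\alt(f)\le2k-2$.

Under condition (c), $f$ commutes with negation. If the geodesic starts at $z$, then $f$ is therefore a polymorphism of $(P\oplus z,Q\oplus z)$, and this pair is as in condition (b).
\end{proof}

\subsection{Concentration}

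For nonempty $S\subseteq A$, let $\Delta(S)$ be the simplex of probability distributions on $S$, with its uniform probability measure. For $f:A^X\to B$ define
\[
\err(f,\mu)=\min_{b\in B}\Pr_{y\sim\mu^X}[f(y)\ne b],\qquad
\err(f)=\max_{\emptyset\ne S\subseteq A}\ \E_{\mu\in\Delta(S)}\err(f,\mu).
\]
A template $\Gamma$ is \emph{concentrated} if $\inf_{f\in\Pol(\Gamma)}\err(f)=0$.

\begin{thm}[General Result]\label{thm:main}
Let $\Gamma$ be a template of bounded alternation. If $\Gamma$ is concentrated, then $\PCSP(\Gamma)$ is in $\mathsf P$. Otherwise $\PCSP(\Gamma)$ is $\NP$-hard.
\end{thm}

The two halves are Theorems~\ref{thm:alg} and~\ref{thm:hard}.

\section{Efficient Algorithms}\label{sec:alg}

This section does not use bounded alternation.

\subsection{Rounding a Generic LP Solution}

Suppose each variable $v$ of an instance has a set $S_v\subseteq A$ of allowed values. The basic LP asks for a distribution $\mu_v$ on $S_v$ for each variable. For each constraint $(P,Q)$ on $(v_1,\dots,v_k)$, it also asks for a distribution on $P$ whose $i$th marginal is $\mu_{v_i}$. The algorithm is as follows.
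\begin{itemize}
\item Start with $S_v=A$ for every $v$.
\item While there are $v$ and $a\in S_v$ such that the LP has no solution with $\mu_v(a)=1$, delete $a$ from $S_v$.
\item Answer NO if some $S_v$ is empty, and YES otherwise.
\end{itemize}

\begin{thm}\label{thm:alg}
If $\Gamma$ is concentrated, this algorithm solves $\PCSP(\Gamma)$ in polynomial time.
\end{thm}

\begin{proof}
Polynomially many LPs are solved. The values of a $P$-satisfying assignment are never deleted, so YES instances are accepted.

Suppose the algorithm accepts an instance with $n$ variables, and let $k$ be the largest arity in $\Gamma$. For each $v$ and $a\in S_v$, fix a solution of the final LP with $\mu_v(a)=1$. Take a convex combination of these solutions with a uniformly random weight vector $\omega$. The map $\omega\mapsto\mu_v(\omega)$ is affine. It is onto $\Delta(S_v)$, because its image contains every vertex. So the law of $\mu_v(\omega)$ is absolutely continuous on $\Delta(S_v)$. Hence there is $\zeta>0$ such that, for every $v$, any subset of $\Delta(S_v)$ of measure at most $\zeta$ contains $\mu_v(\omega)$ with probability less than $1/n$.

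Choose a polymorphism $f:A^X\to B$ with $\err(f)\le\zeta/k$. By Markov's inequality, the set of $\mu\in\Delta(S_v)$ with $\err(f,\mu)\ge1/k$ has measure at most $\zeta$. Thus some $\omega$ has $\err(f,\mu_v(\omega))<1/k$ for all $v$. Let $b_v$ be a most likely value of $f$ under $\mu_v(\omega)^X$.

Consider a constraint $(P,Q)$ on $(v_1,\dots,v_{k'})$. For each element of $X$, independently draw a tuple of $P$ from the distribution of this constraint. The $i$th entries form a vector $y^i\sim\mu_{v_i}(\omega)^X$. With positive probability $f(y^i)=b_{v_i}$ for all $i$, and so $(b_{v_1},\dots,b_{v_{k'}})\in Q$. The instance is therefore $Q$-satisfiable.
\end{proof}

\subsection{Block-Symmetric Polymorphisms}

\begin{lem}\label{lem:block}
A concentrated Boolean template has block-symmetric polymorphisms with arbitrarily large blocks.
\end{lem}

\begin{proof}
Fix $\ell\ge1$, split $[2\ell+1]$ into blocks of sizes $\ell$ and $\ell+1$, and take a polymorphism $f$ with $2^{2\ell+1}\ell(\ell+1)\err(f)<1$. Choose $\omega\in[0,1]$ uniformly. Independently for each coordinate of $f$, let $\pi$ send it to a uniform element of the first block with probability $\omega$, and to a uniform element of the second block otherwise.

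Suppose $y\in\{0,1\}^{2\ell+1}$ has $i$ ones in the first block and $j$ in the second. Given $\omega$, the bits of $y\circ\pi$ are independent with mean $\rho(y)=\omega i/\ell+(1-\omega)j/(\ell+1)$. Let $b(\rho)$ be a most likely value of $f$ on independent bits of mean $\rho$. If $y$ is constant, then $f^\pi(y)=b(\rho(y))$. Otherwise $i/\ell\ne j/(\ell+1)$, so $\rho(y)$ has density at most $\ell(\ell+1)$, and
\[
\Pr_{\omega,\pi}[f^\pi(y)\ne b(\rho(y))]\le\ell(\ell+1)\err(f).
\]
By a union bound, some $\omega$ and $\pi$ have $f^\pi(y)=b(\rho(y))$ for all $y$. This minor depends only on $i$ and $j$.
\end{proof}

\section{Structure of Polymorphisms of Bounded Alternation}\label{sec:structure}

Throughout this section $f:A^X\to B$ satisfies $\alt(f)\le K$, where $K\ge1$, and $N\ge3$ is an integer. Let $\T=\mathbb R/\Z$, and let $\dist$ be the supremum of the circle distances on $\T^X$. A point $x\in\T^X$ is called a \emph{placement}.

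\subsection{Cutting the Circle}

Each point of $\T$ is uniquely $(j+w)/N$ with $j\in\Z_N$ and $w\in[0,1)$. A vector $\xi\in[0,1]^{\Z_N}$ of \emph{cuts} defines $\iota_\xi:\T\to\Z_N$ by
\[
\iota_\xi\Bigl(\frac{j+w}{N}\Bigr)=\begin{cases}j& w<\xi_j,\\ j+1&w\ge\xi_j.\end{cases}
\]
Given a placement $x$, \emph{cell $j$} consists of the $i\in X$ with $\iota_\xi(x_i)=j$. For $a\in A^{\Z_N}$, let $c(x,\xi,a)=a\circ\iota_\xi\circ x\in A^X$ be the input that gives cell $j$ the value $a_j$. Then
\[
f_{x,\xi}(a)=f(c(x,\xi,a))
\]
is a minor of $f$. For $j\in\Z_N$ and $a,a'\in A^{\Z_N}$, define the statistic
\[
G^f_{j,a,a'}(x)=\Pr_{\xi,\xi'}\bigl[f_{x,\xi}(a)\ne f_{x,\xi'}(a')\bigr],
\]
where $\xi$ is uniform and $\xi'$ is obtained by resampling $\xi_j$. Together these form a map $G^f:\T^X\to[0,1]^p$ with $p=Nq^{2N}$. Directly from the definitions,
\begin{equation}\label{eq:compat}
G^{f^\pi}(x)=G^f(x\circ\pi)\qquad\text{for all }\pi:X\to X'\text{ and }x\in\T^{X'}.
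\end{equation}

\begin{lem}\label{lem:lipschitz}
Every component of $G^f$ is $\Lambda$-Lipschitz, where $\Lambda=4N^2(N+2K)$.
\end{lem}

\begin{proof}
We show that for every $a$, and whenever $N\dist(x,x')<\delta<1/2$,
\begin{equation}\label{eq:hybrid}
\Pr_\xi[f_{x,\xi}(a)\ne f_{x',\xi}(a)]\le N(2N+4K)\delta .
\end{equation}
Applying this to $a$ and to $a'$ proves the lemma when $N\dist(x,x')<1/2$. For larger distances the lemma is trivial.

Pass from $x=x^{0}$ to $x'=x^{N}$ in $N$ steps. To get $x^{j+1}$ from $x^{j}$, replace $x_i$ by $x'_i$ for those $i$ with $x_i\in[j/N,(j+1)/N)$. It suffices to bound the probability that step $j$ changes the value of $f$ by $(2N+4K)\delta$. Except with probability $2N\delta$, all cuts lie in $[\delta,1-\delta]$. Fix such values for the cuts other than $\xi_j$. Let $c(\tau)$ and $c'(\tau)$ be the inputs $c(x^{j},\xi,a)$ and $c(x^{j+1},\xi,a)$ when $\xi_j=\tau$.

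A moved coordinate goes from $(j+w)/N$ to $(j+w')/N$, where $w\in[0,1)$ and $|w-w'|<\delta$. It cannot cross cut $j-1$ or cut $j+1$. For $\tau\in[\delta,1-\delta]$, it thus ends in cell $j$ if $w'<\tau$, and in cell $j+1$ otherwise. Put $\alpha=a_{j+1}$ and $\beta=a_j$. If $\alpha=\beta$, then $c'(\tau)=c(\tau)$ and we are done. Otherwise $c(\tau)$ is nondecreasing in $\tau$ for $\le_{\alpha\beta}$, and
\[
c(\tau-\delta)\le_{\alpha\beta}c'(\tau)\le_{\alpha\beta}c(\tau+\delta).
\]
Call $\tau\in[\delta,1-\delta]$ \emph{bad} if $f(c(\tau))\ne f(c'(\tau))$. For a bad $\tau$, one of these two values differs from $f(c(\tau-\delta))$. So some $\alpha\beta$-chain from $c(\tau-\delta)$ to $c(\tau+\delta)$ has a change. For bad points at mutual distance at least $2\delta$, these chains concatenate. There are thus at most $K$ such points, and the bad set has measure at most $4K\delta$. This proves~\eqref{eq:hybrid}.
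\end{proof}

\subsection{Bounding the Total Variation}

Fix a placement $x$ and a set $S\subseteq A$ with $|S|\ge2$. For $\mu\in\Delta(S)$, divide $[0,1]$ into consecutive intervals of lengths $\mu(\alpha)$, $\alpha\in S$. Let $a^\mu:[0,1]\to S$ take the value $\alpha$ on the corresponding interval. Define a function of $2N$ real variables by
\[
\Phi_\mu(y,\xi)=f_{x,\xi}\bigl((a^\mu(y_j))_{j\in\Z_N}\bigr).
\]
For each of the $2N$ directions, take the expected number of changes of $\Phi_\mu$ along a random line in that direction. Let $M(\mu)$ be the sum of these $2N$ numbers. The next bound, which does not depend on $N$, is in the spirit of the Margulis--Russo formula.

\begin{lem}\label{lem:variation}
$\E_{\mu\in\Delta(S)}M(\mu)\le3q^3K$.
\end{lem}

\begin{proof}
Write $a[j\leftarrow\alpha]$ for $a$ with its $j$th entry set to $\alpha$. For distinct $\alpha,\beta\in S$, let $w_j^{\alpha\beta}(a,\xi)$ be the largest number of changes of $f$ along an $\alpha\beta$-chain from $c(x,\xi,a[j\leftarrow\alpha])$ to $c(x,\xi,a[j\leftarrow\beta])$. This number is symmetric in $\alpha,\beta$ and does not depend on $a_j$. Let $w_j$ be its sum over all unordered pairs $\{\alpha,\beta\}\subseteq S$.

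Fix a point $(y,\xi)$ and let $a_j=a^\mu(y_j)$. As $y_j$ runs through $[0,1]$, the value of cell $j$ passes through elements of $S$ without repetition. So $\Phi_\mu$ changes at most $w_j(a,\xi)$ times on this line. Raising $\xi_j$ from its present value to $1$ gives the value $a_j$ to a growing part of cell $j+1$, which causes at most $w_{j+1}(a,\xi)$ changes. Likewise, lowering $\xi_j$ to $0$ causes at most $w_j(a,\xi)$ changes. Therefore
\begin{equation}\label{eq:M}
M(\mu)\le3\sum_j\E_{\xi}\,\E_{a\sim\mu^{\Z_N}}\,w_j(a,\xi).
\end{equation}

Now fix $\xi$, a pair $\alpha\ne\beta$, and the masses of the other elements of $S$. Let $\tau_0$ be the remaining mass. For $0\le\tau\le\tau_0$, let $\mu_\tau$ give mass $\tau$ to $\beta$ and mass $\tau_0-\tau$ to $\alpha$. We couple these distributions using independent uniform numbers $Y_j\in[0,1]$. Set $a_j(\tau)=\beta$ if $Y_j\le\tau$, and $a_j(\tau)=\alpha$ if $\tau<Y_j\le\tau_0$. If $Y_j>\tau_0$, let $a_j(\tau)$ be one of the other elements, determined by $Y_j$ alone and with the prescribed masses.

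As $\tau$ increases, cell $j$ switches from $\alpha$ to $\beta$ at time $Y_j$, provided $Y_j\le\tau_0$. Almost surely these times are distinct. Inserting an optimal chain at each switch produces a single $\alpha\beta$-chain, so
\[
\sum_{j:\,Y_j\le\tau_0}w_j^{\alpha\beta}(a(Y_j),\xi)\le K .
\]
Given $Y_j=\tau$, the other entries of $a(\tau)$ are independent with law $\mu_\tau$. Taking expectations gives
\[
\int_0^{\tau_0}\sum_j\E_{a\sim\mu_\tau^{\Z_N}}\,w_j^{\alpha\beta}(a,\xi)\,d\tau\le K .
\]
In the coordinates $(\mu(\gamma))_{\gamma\ne\alpha}$, the uniform measure on $\Delta(S)$ has density $(|S|-1)!$. The masses we fixed range over a set of volume $1/(|S|-2)!$. Hence $\E_\mu\sum_j\E_aw_j^{\alpha\beta}(a,\xi)\le(|S|-1)K$. Sum over the at most $q^2$ pairs, average over $\xi$, and apply~\eqref{eq:M}.
\end{proof}

\subsection{From Rotation Invariance to Concentration}

For $\gamma\in\T$, write $x+\gamma$ for the placement with $\gamma$ added to every coordinate.

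\begin{thm}\label{thm:structure}
For all $A,B,K$ and $\eps_0>0$ there are $N\ge3$ and $\eta\in(0,1)$ such that the following holds. If $f:A^X\to B$ has $\alt(f)\le K$, and some placement $x$ satisfies
\[
\|G^f(x+1/N)-G^f(x)\|_\infty\le\eta,
\]
then $f$ has a minor $f'$ with $\err(f')<\eps_0$.
\end{thm}

\begin{proof}
Set $\eps=\eps_0/2^{q+2}$, $C=3q^3K/\eps$ and $\kappa=\kappa(C,\eps/|B|)$. Take $N>\max(2,4C/\kappa)$ and $\eta=\kappa/(4N)$. Fix $S\subseteq A$ with $|S|\ge2$. By Lemma~\ref{lem:variation}, all $\mu\in\Delta(S)$ outside a set of measure $\eps$ satisfy $M(\mu)\le C$. Fix such a $\mu$.

Let $I_j(x)$ be the probability that $\Phi_\mu$ changes when $y_j$ and $\xi_j$ are both resampled. Resampling them one at a time shows that $\sum_jI_j(x)\le M(\mu)\le C$. Also, $I_j(x)$ is a convex combination of the numbers $G^f_{j,a,a'}(x)$, with coefficients that do not depend on $x$. Thus $|I_j(x+1/N)-I_j(x)|\le\eta$.

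Let $\sigma$ be the cyclic shift, $(\sigma a)_j=a_{j+1}$. The definition of $\iota_\xi$ gives
\[
c(x+1/N,\xi,a)=c(x,\sigma\xi,\sigma a),
\]
and so $I_j(x+1/N)=I_{j-1}(x)$. Consecutive numbers $I_j(x)$ therefore differ by at most $\eta$. Since the smallest is at most $C/N$, all are at most $C/N+N\eta<\kappa/2$.

For $b\in B$, let $g_b$ be the indicator of $\Phi_\mu=b$, and let $m_b=\E g_b$. Then $\TV(g_b)\le C$. Consider two points that differ by resampling just $y_j$, or just $\xi_j$. Comparing both with a third point in which $y_j$ and $\xi_j$ are resampled afresh shows that these coordinates have influence at most $2I_j(x)<\kappa$ on $g_b$. Lemma~\ref{lem:junta} with $J=\emptyset$ now gives $2m_b(1-m_b)=\|g_b-m_b\|_1\le\eps/|B|$. Consequently
\[
\E_\xi\err(f_{x,\xi},\mu)\le1-\max_bm_b\le\sum_bm_b(1-m_b)\le\eps .
\]
Including the exceptional $\mu$, we get $\E_\xi\E_{\mu\in\Delta(S)}\err(f_{x,\xi},\mu)\le2\eps$. For $|S|=1$ this quantity is zero. Summing over $S$ gives $\E_\xi\err(f_{x,\xi})\le2^{q+1}\eps<\eps_0$, so some $f_{x,\xi}$ is the required minor.
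\end{proof}

\section{Hardness Arguments}\label{sec:hardness}

This section follows the method of~\cite{OAI}. For nonempty sets of integers, write $I<J$ if $\max I<\min J$.

\subsection{Aligning Lists}

\begin{lem}\label{lem:align}
For all $s,d\ge1$ there is $r\ge2$ with the following property. Suppose each nonempty $I\subseteq[r]$ has a list $\cL(I)\subseteq Z$ of size at most $d$, and $\cL(I)\cap\cL(J)=\emptyset$ whenever $I<J$. Then there are $Y\subseteq[r]$ with $|Y|=s$ and a map $h:Z\to Y$ such that $h(\cL(I))\subseteq I$ for all nonempty $I\subseteq Y$.
\end{lem}

\begin{proof}
For $z$ in some list, let $b(z)=\max\{\min I:z\in\cL(I)\}$. The disjointness hypothesis gives $\min I\le b(z)\le\max I$ whenever $z\in\cL(I)$.

For $3\le k\le s+2$, color a set $T=\{t_1<\dots<t_k\}\subseteq[r]$ by the set of those $i\in[k-1]$ for which
\[
t_i\le b(z)<t_{i+1}\quad\text{for some }z\in\cL(T\setminus\{t_i,t_{i+1}\}).
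\]
By Ramsey's theorem, if $r$ is large in terms of $s$ and $d$, there is a set $H=\{n_1<n_2<\cdots\}$ of size $2s+d+2$ such that, for each of these $k$, all $k$-subsets of $H$ have the same color.

We claim that these colors are empty. Suppose $i$ belongs to the color for size $k$. Take $k+d$ elements of $H$, and let $I$ consist of the first $i-1$ and the last $k-i-1$ of them. The other $d+2$ elements bound $d+1$ disjoint half-open intervals. Adding the endpoints of any one interval to $I$ shows that this interval contains $b(z)$ for some $z\in\cL(I)$. This contradicts $|\cL(I)|\le d$.

Let $Y=\{n_2,n_4,\dots,n_{2s}\}$. If $n_l\le b(z)<n_{l+1}$ with $l\le2s$, let $h(z)$ be whichever of $n_l,n_{l+1}$ lies in $Y$. Define $h$ arbitrarily elsewhere. If $I\subseteq Y$ and $z\in\cL(I)$, then $n_2\le b(z)\le n_{2s}$, so such an $l$ exists. One of $n_l,n_{l+1}$ lies in $I$, since otherwise $I\cup\{n_l,n_{l+1}\}$ would have a nonempty color. As $I\subseteq Y$, this element is $h(z)$.
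\end{proof}

\subsection{Finding an Almost Invariant Placement}

A \emph{tower} of height $r$ consists of nonempty finite sets $Z_1,\dots,Z_r$ and maps $\pi_{jk}:Z_j\to Z_k$ for $j\le k$, with $\pi_{jj}$ the identity and $\pi_{kl}\circ\pi_{jk}=\pi_{jl}$. For a function $G$ on $\T^{Z_1}$, let $G|_j$ be the function $x\mapsto G(x\circ\pi_{1j})$ on $\T^{Z_j}$.

\begin{prop}\label{prop:rotation}
For all $\Lambda\ge1$, $p\ge1$ and $\eta\in(0,1)$ there are integers $r,d$ and a rule with the following properties. Take a tower of height $r$ and a map $G:\T^{Z_1}\to[0,1]^p$ with $\Lambda$-Lipschitz components. The rule assigns to each nonempty $I\subseteq[r]$ a list $\cL(I)\subseteq Z_{\max I}$ of size at most $d$, which depends only on $I$, on $G|_{\min I}$, and on the maps $\pi_{jk}$ with $j,k\in I$. For every $\gamma\in\T$, at least one of the following holds.
\begin{enumerate}
\item[(i)] There are $I<J$ with $\pi_{\max I,\,r}(\cL(I))\cap\pi_{\max J,\,r}(\cL(J))\ne\emptyset$.
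\item[(ii)] There is $x\in\T^{Z_1}$ with $\|G(x+\gamma)-G(x)\|_\infty\le\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Constants.} Put
\[
\eps=\frac{\eta}{2p},\qquad\kappa=\kappa(\Lambda,\eps),\qquad m=\Bigl\lceil\frac{4\Lambda}{\kappa}\Bigr\rceil,\qquad\lambda=\frac{\kappa}{8p\Lambda}.
\]
Let $\mathcal D$ be the distribution on $\{0,\dots,m\}$ in which $k$ has probability proportional to $\lambda^k$. Choose $s$ so that $s$ independent samples from $\mathcal D$ all miss $m$ with probability at most $1/4$. Then put
\[
\eps'=\frac{\kappa}{8ps},\qquad\kappa'=\kappa(s\Lambda,\eps'),\qquad d=\Bigl\lceil\frac{(m+1)^s\,p\,s\Lambda}{\kappa'}\Bigr\rceil,
\]
and take $r$ from Lemma~\ref{lem:align}.

\smallskip\noindent\textbf{Lists.} For $t\in\{0,\dots,m\}^r$ and $\theta=(\theta_1,\dots,\theta_r)\in\prod_j[0,1]^{Z_j}$, define
\[
x_t(\theta)=\sum_j\frac{t_j}{m}\,\theta_j\circ\pi_{1j}\pmod1,\qquad g_{t,\nu}(\theta)=G_\nu(x_t(\theta))\quad(\nu\in[p]).
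\]
Suppose $t$ has support $I$, with $1\le|I|\le s$. Then $g_{t,\nu}$ is $s\Lambda$-Lipschitz and depends only on the coordinates $(j,z)$ with $j\in I$ and $z\in Z_j$. It is determined by $t$, $G|_{\min I}$ and the maps $\pi_{\min I,\,j}$ for $j\in I$.

Call $(j,z)$ \emph{heavy for $I$} if its influence on $g_{t,\nu}$ is at least $\kappa'$ for some $\nu$ and some $t$ with support $I$. By~\eqref{eq:lip}, at most $d$ coordinates are heavy for $I$. By Lemma~\ref{lem:junta}, each such $g_{t,\nu}$ is within $\eps'$ in $L^1$ of a function of these coordinates. Let
\[
\cL(I)=\{\pi_{j,\,\max I}(z):(j,z)\text{ is heavy for }I\},
\]
and let $\cL(I)=\emptyset$ if $|I|>s$. These lists have the stated size and dependence.

\smallskip\noindent\textbf{A random placement.} Assume (i) fails. Lemma~\ref{lem:align}, applied to the lists $\pi_{\max I,\,r}(\cL(I))$, gives $Y\subseteq[r]$ of size $s$ and $h:Z_r\to Y$ such that
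\begin{equation}\label{eq:home}
h(\pi_{jr}(z))\in I\qquad\text{whenever $I\subseteq Y$ and $(j,z)$ is heavy for $I$.}
\end{equation}
Draw $t_j\sim\mathcal D$ independently for $j\in Y$, set $t_j=0$ for $j\notin Y$, and draw $\theta$ uniformly. For $\varphi\in[0,1]^Y$ define
\[
W_{t,\theta,\nu}(\varphi)=G_\nu\bigl(x_t(\theta)+\varphi\circ h\circ\pi_{1r}\bigr),\qquad D_{\nu,\ell}(t,\theta)=\Inf_\ell(W_{t,\theta,\nu})\quad(\ell\in Y).
\]
Each $W_{t,\theta,\nu}$ is $\Lambda$-Lipschitz, so $\sum_\ell D_{\nu,\ell}(t,\theta)\le\Lambda$. We show that, with positive probability, $D_{\nu,\ell}(t,\theta)<\kappa$ for all $\nu$ and $\ell$.

\smallskip\noindent\textbf{Case 1,} $t_\ell\ge1$. Let $t'$ be $t$ with $t_\ell$ lowered by one. Then $\dist(x_t(\theta),x_{t'}(\theta))\le1/m$, so $D_{\nu,\ell}$ changes by at most $2\Lambda/m\le\kappa/2$. For fixed $\ell$ the map $t\mapsto t'$ is injective, and $\Pr[t]=\lambda\Pr[t']$. Therefore, for each $\nu$,
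\[
\sum_{\ell\in Y}\Pr[t_\ell\ge1\text{ and }D_{\nu,\ell}\ge\kappa]\le\lambda\sum_{\ell\in Y}\Pr[D_{\nu,\ell}\ge\kappa/2]\le\frac{2\lambda\Lambda}{\kappa}=\frac1{4p}.
\]
So with probability at least $3/4$, no pair $(\nu,\ell)$ has both $t_\ell\ge1$ and $D_{\nu,\ell}\ge\kappa$.

\smallskip\noindent\textbf{Case 2,} $t_\ell=0$. With probability at least $3/4$, some $j$ has $t_j=m$. Fix such $t$ and $j$, and let $I$ be the support of $t$. Obtain $\theta^\varphi$ from $\theta$ by adding $\varphi\circ h\circ\pi_{jr}$ to $\theta_j$ modulo $1$. Layer $j$ has coefficient exactly $1$, so $W_{t,\theta,\nu}(\varphi)=g_{t,\nu}(\theta^\varphi)$. For every fixed $\varphi$, the point $\theta^\varphi$ is uniform.

If $\varphi$ and $\varphi'$ differ only at $\ell\notin I$, then by~\eqref{eq:home} the points $\theta^\varphi$ and $\theta^{\varphi'}$ agree on all coordinates that are heavy for $I$. Hence $\E_\theta D_{\nu,\ell}(t,\theta)\le2\eps'$. By Markov's inequality, the probability over $\theta$ that $D_{\nu,\ell}\ge\kappa$ for some $\nu$ and some $\ell\in Y\setminus I$ is at most $2ps\eps'/\kappa=1/4$.

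\smallskip\noindent\textbf{Conclusion.} The three exceptional events have total probability at most $3/4$. Fix $(t,\theta)$ outside them. By Lemma~\ref{lem:junta}, each $W_{t,\theta,\nu}$ is within $\eps$ in $L^1$ of a constant. Let $x=x_t(\theta)+\varphi\circ h\circ\pi_{1r}$ with $\varphi$ uniform. Adding $\gamma$ modulo $1$ to all coordinates of $\varphi$ preserves its law and replaces $x$ by $x+\gamma$. Thus
\[
\E_\varphi\sum_{\nu}|G_\nu(x+\gamma)-G_\nu(x)|\le2p\eps=\eta,
\]
and some $\varphi$ gives (ii).
\end{proof}

\subsection{The Reduction}

A Label Cover instance is a bipartite multigraph $(U,V,E)$ with a map $\pi_e:[R]\to[L]$ for each edge $e=(u,v)$. A labeling gives each $v\in V$ a label in $[R]$ and each $u\in U$ a label in $[L]$. It satisfies $e$ if $\pi_e$ sends the label of $v$ to the label of $u$. We use the standard consequence of the PCP theorem and parallel repetition.

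\begin{prop}[\cite{ALMSS,Raz}]\label{prop:lc}
For every $\vartheta>0$ there are $L,R$ such that it is $\NP$-hard to distinguish instances in which some labeling satisfies all edges from instances in which every labeling satisfies less than a $\vartheta$ fraction of the edges.
\end{prop}

\begin{thm}\label{thm:hard}
If $\Gamma$ has bounded alternation and is not concentrated, then $\PCSP(\Gamma)$ is $\NP$-hard.
\end{thm}

\begin{proof}
Fix $K\ge1$ and $\eps_0>0$ such that every polymorphism has $\alt(f)\le K$ and $\err(f)\ge\eps_0$. Take $N,\eta$ from Theorem~\ref{thm:structure}, take $\Lambda$ from Lemma~\ref{lem:lipschitz}, and let $p=Nq^{2N}$. Take $r,d$ from Proposition~\ref{prop:rotation}. We reduce from Label Cover with $\vartheta=4^{-r}d^{-2}$. All these numbers, and hence $L$ and $R$, depend only on $\Gamma$.

For $j\in[r]$, a \emph{question at layer $j$} is a tuple $w\in U^{j-1}\times V^{r-j}$. Its label set is $Z_j=[L]^{j-1}\times[R]^{r-j}$. A sequence $\mathbf e=(e_1,\dots,e_{r-1})$ of edges $e_i=(u_i,v_i)$ determines the questions
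\[
w_j(\mathbf e)=(u_1,\dots,u_{j-1},v_j,\dots,v_{r-1}).
\]
It also determines a tower, in which $\pi_{jk}$ applies $\pi_{e_i}$ in each position $i$ with $j\le i<k$ and leaves the other positions unchanged.

For each question $w$ at layer $j$, create variables $F_w(y)$ for $y\in A^{Z_j}$. For each $(P,Q)\in\Gamma$, and all $y^1,\dots,y^k\in A^{Z_j}$ with $(y^1_z,\dots,y^k_z)\in P$ for every $z\in Z_j$, impose $(P,Q)$ on $(F_w(y^1),\dots,F_w(y^k))$. Finally, for all $\mathbf e$, $j<r$ and $y\in A^{Z_{j+1}}$, merge $F_{w_{j+1}(\mathbf e)}(y)$ and $F_{w_j(\mathbf e)}(y\circ\pi_{j,j+1})$ into one variable. This takes polynomial time.

\begin{itemize}
\item \emph{Completeness.} A labeling that satisfies every edge gives each question $w$ a label $z_w$, position by position. The assignment $F_w(y)=y(z_w)$ respects the merges and puts every constrained tuple in its $P$.

\item \emph{Soundness.} A $Q$-satisfying assignment gives polymorphisms $f_w$ such that $f_{w_k(\mathbf e)}=(f_{w_j(\mathbf e)})^{\pi_{jk}}$ for all $\mathbf e$ and $j\le k$. For each $\mathbf e$, apply Proposition~\ref{prop:rotation} to its tower, with $G=G^{f_{w_1(\mathbf e)}}$ and $\gamma=1/N$. By~\eqref{eq:compat}, $G|_j=G^{f_{w_j(\mathbf e)}}$. Alternative (ii) is impossible, since Theorem~\ref{thm:structure} would then give a polymorphism with $\err<\eps_0$. So (i) holds for every $\mathbf e$.

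Some fixed pair $I<J$ witnesses (i) for at least a $4^{-r}$ fraction of all $\mathbf e$. Let $i=\max I$, so $i\le r-1$. Fix the edges other than $e_i$ so that this pair witnesses (i) for at least a $4^{-r}$ fraction of the choices of $e_i=(u,v)$.

The question $w_{\min I}(\mathbf e)$ has $v$ in position $i$, and the maps between layers of $I$ do not use $e_i$. Hence $\cL(I)$ depends only on $v$. The $i$th entries of its elements form a set $T_v\subseteq[R]$ of size at most $d$. Similarly, $w_{\min J}(\mathbf e)$ has $u$ in position $i$, and the maps between layers of $J$ do not use $e_i$. So the $i$th entries of the elements of $\cL(J)$ form a set $T_u\subseteq[L]$ of size at most $d$, depending only on $u$.

In position $i$, the map $\pi_{\max I,\,r}$ applies $\pi_{e_i}$, while $\pi_{\max J,\,r}$ is the identity. Thus $\pi_{e_i}(T_v)\cap T_u\ne\emptyset$ whenever $(I,J)$ witnesses (i). Label each vertex by a uniform element of its set, or arbitrarily if the set is empty. In expectation this satisfies at least a $4^{-r}d^{-2}=\vartheta$ fraction of the edges.
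\end{itemize}
Hence the Label Cover instances of value less than $\vartheta$ map to NO instances, as required.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Consequences for Boolean and Ordered PCSPs}\label{sec:boolean}

\subsection{The Boolean Dichotomy}

We use four published results.
\begin{enumerate}
\item[(1)] Boolean templates with the same polymorphisms define polynomial-time equivalent problems~\cite[Theorem 6.1]{BG}.

\item[(2)] If $\Gamma$ has block-symmetric polymorphisms with arbitrarily large blocks, then $\PCSP(\Gamma)$ is in $\mathsf P$~\cite{BGWZ}.

\item[(3)] If $\Gamma$ is symmetric and Boolean, then $\PCSP(\Gamma)$ is $\NP$-hard unless $\Pol(\Gamma)$ contains a constant, or contains one of the following families or its negation: all ANDs, all ORs, all odd parities, all alternating thresholds, or all $\rho$-thresholds for some fixed rational $\rho\in(0,1)$~\cite{FKOS}. Each exception supplies block-symmetric polymorphisms with arbitrarily large blocks.

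\item[(4)] Let $\mathcal R$ be a finite set of Boolean relations, viewed as pairs $(P,P)$. Then either every function in $\Pol(\mathcal R)$ is monotone or depends on at most one variable, or else $\Pol(\mathcal R)=\Pol(\mathcal R')$ for a finite set $\mathcal R'$ of symmetric relations.
\end{enumerate}
Statement (4) is read off from Post's lattice~\cite{Post} and the table of defining relations in~\cite{BRSV}. In the notation used there, the clones contained in neither $\mathrm M$ nor $\mathrm N$ are
\[
\mathrm{BF},\ \mathrm R_0,\mathrm R_1,\mathrm R_2,\quad\mathrm D,\mathrm D_1,\quad\mathrm L,\mathrm L_0,\dots,\mathrm L_3,\quad\mathrm S_0^k,\mathrm S_{02}^k,\mathrm S_1^k,\mathrm S_{12}^k\ \ (k\ge2),
\]
together with $\mathrm S_0,\mathrm S_{02},\mathrm S_1,\mathrm S_{12}$, which no finite set of relations defines. Each displayed clone is defined by finitely many of the symmetric relations $\{0\}$, $\{1\}$, $\neq$, $\mathrm{OR}_k$, $\mathrm{NAND}_k$ and $x_1\oplus x_2\oplus x_3\oplus x_4=0$.

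\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
The tractable case is (2). Suppose that $\Gamma$ does not have block-symmetric polymorphisms with arbitrarily large blocks. By Lemma~\ref{lem:block}, $\Gamma$ is not concentrated. So Theorem~\ref{thm:hard} gives $\NP$-hardness whenever $\Gamma$ has bounded alternation. By Proposition~\ref{prop:alt}, this settles cases (b) and (c).

In case (a), write $\Gamma=\Gamma_0\cup\mathcal R$, where $\Gamma_0$ is symmetric and $\mathcal R$ consists of pairs $(P,P)$. Then $\Pol(\Gamma)=\Pol(\Gamma_0)\cap\Pol(\mathcal R)$. In the first alternative of (4), every polymorphism of $\Gamma$ has alternation at most $1$, and we are done. In the second, $\Gamma$ has the same polymorphisms as the symmetric template $\Gamma_0\cup\mathcal R'$. That template is $\NP$-hard by (3), and so $\PCSP(\Gamma)$ is $\NP$-hard by (1).
\end{proof}

\subsection{Ordered Templates}

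We end with the dichotomy for ordered templates. In the Boolean case it has exactly the form that~\cite{BGS} obtained conditionally. A \emph{threshold function} is a Boolean function that equals $1$ exactly when the number of ones in its input is at least a given integer.

\begin{cor}
Let $\Gamma$ contain a pair $(\le,\preceq)$, where $\le$ is a linear order on $A$ and $\preceq$ is a partial order on $B$. Then $\PCSP(\Gamma)$ is either solved by the algorithm of Section~\ref{sec:alg} or $\NP$-hard. If $\Gamma$ is Boolean and contains $(\le,\le)$, then $\PCSP(\Gamma)$ is in $\mathsf P$ when $\Gamma$ has threshold polymorphisms of arbitrarily large arity, and is $\NP$-hard otherwise.
\end{cor}

\begin{proof}
The first statement combines Proposition~\ref{prop:alt} with Theorems~\ref{thm:alg} and~\ref{thm:hard}.

For the second, threshold functions are symmetric, so tractability follows from (2). By Theorem~\ref{thm:boolean}(b), it remains to show that block-symmetric polymorphisms with arbitrarily large blocks yield threshold polymorphisms of arbitrarily large arity. All polymorphisms are monotone. The Shapley values of a monotone function are nonnegative and sum to at most $1$, and they agree within each block of symmetry. If all blocks have size at least $\ell$, all Shapley values are therefore at most $1/\ell$. It is proved unconditionally in~\cite[Section 3]{BGS} that for every $n\ge2$ there is $\delta>0$ such that a monotone function with all Shapley values at most $\delta$ has a threshold minor of arity $n$ or $n+1$. Taking $\ell\ge1/\delta$ finishes the proof.
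\end{proof}

\end{document}
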